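\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\de}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\nq}{{\neq}}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}

\title[Stability of the 3D Kolmogorov flow]{Stability of the three-dimensional Kolmogorov flow under perturbations of size $\nu^{3/2}$}
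\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the three-dimensional Kolmogorov flow, on a torus whose streamwise period is shorter than the period of the force, is nonlinearly stable under $H^2$ perturbations of size $c\nu^{3/2}$. The exponent $3/2$ was conjectured by Wei and Zhang, and the exponent previously known was $7/4$. The main step is to show that enhanced dissipation and inviscid damping survive the addition of a streak of size $c\nu^{1/2}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
We study the incompressible Navier--Stokes equations driven by a sinusoidal force:
\begin{equation}\label{NS}
\pa_t \mathbf v+\mathbf v\cdot\na \mathbf v+\na P=\nu\de \mathbf v+\nu\cos y\ \mathbf e_1,\qquad \na\cdot \mathbf v=0 .
\end{equation}
The velocity $\mathbf v$ and the pressure $P$ are periodic in $(x,y,z)$, with periods $2\pi/\alpha$, $2\pi$ and $2\pi/\alpha'$. The viscosity $\nu$ is the inverse of the Reynolds number. Throughout, $\alpha>1$ and $\alpha'>0$ are fixed. The Kolmogorov flow is the stationary solution $U(y)\mathbf e_1$ with $U(y)=\cos y$. It is linearly stable for every $\nu$ when $\alpha>1$, and linearly unstable for small $\nu$ when $\alpha<1$; see \cite{MS,LWZ}. The perturbation $u=(u^1,u^2,u^3)=\mathbf v-U\mathbf e_1$ solves
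\begin{equation}\label{pert}
\pa_t u+U\pa_xu+U'u^2\mathbf e_1+u\cdot\na u+\na P=\nu\de u,\qquad \na\cdot u=0,\qquad u(0)=u_{\rm in}.
\end{equation}

The basin of attraction of a linearly stable shear flow may shrink as $\nu\to0$. The transition threshold problem of L. N. Trefethen et al. \cite{TTRD} asks for the smallest $\beta$ such that
\[
\|u_{\rm in}\|\le c\nu^\beta\quad\Longrightarrow\quad\text{stability}.
\]
For the three-dimensional Couette flow in Sobolev spaces, J. Bedrossian, P. Germain and N. Masmoudi \cite{BGM} proved $\beta\le3/2$. D. Wei and Z. Zhang \cite{WZ} reached $\beta\le1$, and Q. Chen, Wei and Zhang \cite{CWZ} obtained the same exponent in a channel.

Less is known when the profile has critical points. Mixing is slow near these points, and the enhanced dissipation rate drops from $\nu^{1/3}$ to $\nu^{1/2}$. For the two-dimensional Kolmogorov flow this rate was established in \cite{WZZ,IMM}, and nonlinear thresholds for the unforced flow were obtained in \cite{WZZ,CJWZ}. In three dimensions, T. Li, Wei and Zhang \cite{LWZ} proved $\beta\le7/4$ for \eqref{pert} in $H^2$. The same exponent was obtained for the plane Poiseuille flow by Chen, S. Ding, Z. Lin and Zhang \cite{CDLZ}. To our knowledge, neither bound has been improved. On the other hand, the formal analysis of S. J. Chapman \cite{Ch} gives the exponent $3/2$ for streamwise vortices in the Poiseuille flow. Wei and Zhang conjectured that $\beta\le3/2$ for non-monotone flows such as the Kolmogorov flow; see the third remark after the main theorem of \cite{WZ}.

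The obstacle is the lift-up effect. A perturbation of size $\ep$ creates a streak $W(t,y,z)\mathbf e_1$ of size $\delta=\ep/\nu$. The streak adds the term $2\pa_x\pa_y(\pa_zW\,u^3)$ to the equation for $\de u^2$. If this term is treated as a force, it costs a factor $\delta\nu^{-3/4}$, which is small only when $\ep\ll\nu^{7/4}$. At the conjectured threshold the factor is of order $\nu^{-1/4}$.

The following theorem proves the conjecture for the Kolmogorov flow. We write $f_0$ for the $x$-average of $f$, and set $f_\nq=f-f_0$ and $\na_h=(\pa_x,\pa_z)$.

\begin{theorem}\label{thm:main}
There are constants $c_0,a,C>0$, depending only on $\alpha$ and $\alpha'$, with the following property. Let $0<\nu\le1/4$, and let $u_{\rm in}\in H^2$ be divergence-free with
\begin{equation}\label{small}
\ep:=\|u_{\rm in}\|_{H^2}\le c_0\nu^{3/2}.
\end{equation}
Then the strong solution of \eqref{pert} is global. For all $t\ge0$,
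\begin{gather}
\|\na_h\pa_xu^1(t)\|_{L^2}+\|\na_h\na u^2_\nq(t)\|_{L^2}+\|\na_h^2u^3_\nq(t)\|_{L^2}\le C\ep\, e^{-a\nu^{1/2}t},\label{ED}\\
\nu\|u_0^1(t)\|_{H^1}+\|u^2_0(t)\|_{H^2}+\|u_0^3(t)\|_{H^1}\le C\ep ,\label{avg}
\end{gather}
and the following inviscid damping estimate holds:
\begin{equation}\label{ID}
\int_0^\infty e^{2a\nu^{1/2}t}\|\na u^2_\nq(t)\|_{L^2}^2\,dt\le C\ep^2 .
\end{equation}
If $u_{\rm in}$ has mean zero, then $\|u(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

\begin{rmk}
After rescaling, the setting of \cite{LWZ} is the case $\alpha=\alpha'=1/k_f$ with $k_f\in(0,1)$. Thus Theorem \ref{thm:main} enlarges the admissible perturbations by the factor $\nu^{-1/4}$, on the same domains and in the same norm. Unlike \cite{LWZ}, we do not estimate $\pa_y^2u^2_\nq$.
\end{rmk}

\begin{rmk}
We combine enhanced dissipation with inviscid damping as in the work of S. He \cite{He} on a chemotaxis-fluid system, which builds on the multipliers of \cite{BVW}. There, two unknowns of very different sizes are coupled in both directions. In coordinates that move with the shear, the elliptic fields in the coupling are controlled by a time-integrated damping estimate which costs no power of the viscosity, and the remaining derivative is absorbed by the dissipation. A similar balance holds here between two combinations of velocity components whose sizes differ by $\nu^{1/4}$.

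The multipliers of \cite{He} are tied to the Couette flow, so we obtain the damping estimate from the three-term recurrence of Meshalkin and Sinai \cite{MS}. We regard it as a discrete Schr\"odinger equation with a repulsive potential. N. Zhang \cite{Zh} has used the continuous version of this structure, with a dilation multiplier, to prove a damping estimate in the norm $Y$ below for the two-dimensional Poiseuille flow. Our unknown $N$ in Section \ref{Sect:Streak} is modeled on the good unknown $u^2+(\pa_zV/\pa_yV)u^3$ of \cite{WZ}, where $V=U+W$. That unknown is singular at the critical points, and $N$ is not. The anisotropic norms in the nonlinear estimates follow \cite{WZ,LWZ}, and a splitting of $u_0^1$ similar to ours appears in \cite{CWZ}.
\end{rmk}

\begin{rmk}
We prove the upper bound $\beta\le3/2$, which is what \cite{WZ} conjectures. We do not prove instability above this size, and we do not treat the Poiseuille flow or the borderline case $\alpha=1$.
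\end{rmk}

Section \ref{Sect:Sketch} reduces Theorem \ref{thm:main} to a bootstrap proposition and states the linear theorem behind it. Section \ref{Sect:Damping} contains the damping estimates, Section \ref{Sect:Streak} proves the linear theorem, and Section \ref{Sect:NL} closes the bootstrap. A product estimate and the resolvent estimate are proved in the appendix.

\section{Sketch of the Proof}\label{Sect:Sketch}
We first separate the large part of the $x$-average. Define the streak $W(t,y,z)$ by
\begin{equation}\label{W}
(\pa_t-\nu\de)W=-U'u_0^2,\qquad W(0)=0,
\end{equation}
and set
\[
r=u_0^1-W,\qquad b=(u_0^2,u_0^3),\qquad \bar u=(r,u_0^2,u_0^3),\qquad V=U+W .
\]
Then $u=W\mathbf e_1+\bar u+u_\nq$. The remainder $u_\nq$ solves
\begin{equation}\label{lin}
(\pa_t+V\pa_x-\nu\de)u_\nq+(V_yu_\nq^2+V_zu^3_\nq)\mathbf e_1+\na P_\nq=G,\qquad\na\cdot u_\nq=0,
\end{equation}
with
\begin{equation}\label{G}
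G=-\bar u\cdot\na u_\nq-u_\nq\cdot\na\bar u-(u_\nq\cdot\na u_\nq)_\nq .
\end{equation}
The averages solve, in the variables $(y,z)$,
\begin{align}
(\pa_t-\nu\de)b+\na P_0&=\Phi:=-b\cdot\na b-\big(u_\nq\cdot\na(u^2_\nq,u^3_\nq)\big)_0,\qquad \na\cdot b=0,\label{b}\\
(\pa_t-\nu\de)r&=-b\cdot\na(r+W)-(u_\nq\cdot\na u^1_\nq)_0 .\label{r}
\end{align}
By incompressibility, the right-hand sides of \eqref{W}, \eqref{b} and \eqref{r} have mean zero.

Let $\|\cdot\|$ be the spatial $L^2$ norm. On a time interval $[0,T]$ we write $\|f\|_\gamma=\|e^{\gamma t}f\|_{L^2(0,T;L^2)}$. Put
\[
\mathbf U=(\na_h\pa_xu^1_\nq,\ \na_h\na u_\nq^2,\ \na_h^2u_\nq^3),\qquad \fe(t)=\|\mathbf U(t)\|,\qquad \fd(t)=\|\na\mathbf U(t)\|.
\]
With $\gamma=a\nu^{1/2}$, the three energies are
\begin{align*}
\cE_\nq(T)&=\sup_{[0,T]}e^{\gamma t}\fe+\nu^{1/2}\|\na\mathbf U\|_\gamma+\|\na u^2_\nq\|_\gamma,\\
\cE_b(T)&=\sup_{[0,T]}\big(\|b\|_{H^1}+\|\de u_0^2\|\big)+\nu^{1/2}\|(\na^2b,\na\de u_0^2)\|_{L^2(0,T;L^2)},\\
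\cE_r(T)&=\sup_{[0,T]}\|r\|_{H^1}.
\end{align*}

Most of the work goes into the next theorem, in which $W$ and $G$ are arbitrary.

\begin{theorem}[Linear stability of streaks]\label{thm:lin}
There are $c_*,a\in(0,1)$ such that the following holds for $0<\nu\le1/4$ and $\gamma=a\nu^{1/2}$. Let $W(t,y,z)$ be real, with $W(0)=0$ and
\begin{equation}\label{Wsmall}
\|W\|_{L^\infty(0,T;H^4)}+\nu^{-1}\|(\pa_t-\nu\de)W\|_{L^\infty(0,T;H^2)}\le c_*\nu^{1/2}.
\end{equation}
Then every solution $u_\nq\in C([0,T];H^2)\cap L^2(0,T;H^3)$ of \eqref{lin} with zero $x$-average satisfies
\[
\cE_\nq(T)\lesssim\|u_\nq(0)\|_{H^2}+\nu^{-1/2}\|(\pa_xG,\pa_zG^2,\pa_zG^3)\|_\gamma .
\]
\end{theorem}

The idea is as follows. The part of $u^3_\nq$ that is generated by lift-up has the form $U'\zeta$, where $\zeta$ is essentially the vertical displacement of the fluid. Because of the factor $U'$, its effect on $u^2_\nq$ is removed by passing to $N=u^2_\nq+W_z\zeta$, and no division by $U'$ is needed. The part of $u_\nq^3$ that still needs attention is called $g$. It is forced by $\delta\na u^2_\nq$, so inviscid damping makes it smaller than $\de N$ by a factor $\nu^{1/4}$. Its effect on $\de N$ costs the factor $\delta\nu^{-3/4}$. The product of the two factors is $\delta\nu^{-1/2}\le c_*$.

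We also use the classical local theory and the Prodi--Serrin criterion; see, e.g., \cite{RRS}. The smooth force in \eqref{NS} does not affect their proofs.

\begin{theorem}\label{thm:local}
For divergence-free $u_{\rm in}\in H^2$, problem \eqref{pert} has a unique maximal solution $u\in C([0,T_{\max});H^2)\cap L^2_{\rm loc}([0,T_{\max});H^3)$. If $T_{\max}<\infty$, then $u\notin L^4(0,T_{\max};L^6)$.
\end{theorem}

For $T<T_{\max}$ and a constant $\cB\ge1$, consider the \textbf{Hypotheses}
\begin{equation}\label{Hyp}
\cE_\nq(T)\le2\cB\ep,\qquad \cE_b(T)\le2\cB\ep,\qquad \cE_r(T)\le2\cB\nu^{-1/2}\ep .
\end{equation}

\begin{pro}\label{pro:boot}
If $\cB$ is large enough, and then $c_0$ is small enough, \eqref{small} and \eqref{Hyp} imply
\begin{equation}\label{Con}
\cE_\nq(T)\le\cB\ep,\qquad \cE_b(T)\le\cB\ep,\qquad \cE_r(T)\le\cB\nu^{-1/2}\ep .
\end{equation}
\end{pro}

\begin{proof}[Proof of Theorem \ref{thm:main}]
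We may assume $\ep>0$. The energies are continuous in $T$, and they are $O(\ep)$ at $T=0$. By Proposition \ref{pro:boot}, \eqref{Con} holds for every $T<T_{\max}$. Together with the bound \eqref{Wbound} for $W$, this gives \eqref{ED}--\eqref{ID} up to $T_{\max}$. In particular $u_0\in L^\infty_tL^6$. Lemma \ref{lem:prod} gives $\|u_\nq\|_{L^\infty}^2\lesssim\fe\fd$, so $u_\nq\in L^4_tL^\infty$. Hence $T_{\max}=\infty$ by Theorem \ref{thm:local}.

The mean of $u$ is conserved. If it vanishes, the $L^2$ energy estimates, Poincar\'e's inequality and Lemma \ref{lem:prod} give
\[
\tfrac{d}{dt}\|b\|^2+\tfrac{\nu}{C}\|b\|^2\lesssim\nu^{-1}(\fe\fd)^2,\qquad
\tfrac{d}{dt}\|u_0^1\|^2+\tfrac{\nu}{C}\|u_0^1\|^2\lesssim\nu^{-1}\big(\|b\|^2+(\fe\fd)^2\big).
\]
Since $\fe\fd\in L^2(0,\infty)$, first $\|b\|^2$ and then $\|u_0^1\|^2$ are integrable and tend to zero.
\end{proof}

\subsection{Notations}
The constants in $\lesssim$ and $\approx$ depend only on $\alpha$ and $\alpha'$. Derivatives of the coefficients are often written as subscripts, and $[A,B]=AB-BA$.

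In Sections \ref{Sect:Damping} and \ref{Sect:Streak} we fix one Fourier mode $e^{ikx}$ with $k\ge\alpha$. Negative $k$ follows by complex conjugation. The unknowns then depend on $(t,y,z)$, and
\[
\na=(ik,\pa_y,\pa_z),\quad \La=(k^2-\pa_z^2)^{1/2},\quad \de=\pa_y^2-\La^2,\quad |\na|=(-\de)^{1/2}.
\]
Thus $\|f\|\le k\|f\|\le\|\La f\|\le\|\na f\|$. We use the operators
\[
\cL=\pa_t+ikV-\nu\de,\qquad \cO N=\cL\de N+ikUN,
\]
and the norms
\begin{gather*}
\|f\|_X=\sup_{[0,T]}e^{\gamma t}\|f\|+\nu^{1/2}\|\na f\|_\gamma+(\nu k)^{1/4}\|f\|_\gamma,\qquad
\|f\|_Y=\|f\|_X+k^{1/2}\||\na|^{-1}f\|_\gamma,\\
\|f\|_{X'}=\inf_{f=f_1+f_2}\Big\{(\nu k)^{-1/4}\|f_1\|_\gamma+\nu^{-1/2}\||\na|^{-1}f_2\|_\gamma\Big\}.
\end{gather*}
We will often use the consequence
\begin{equation}\label{absorb}
\nu^{1/2}\|f\|_{X'}\le\nu^{1/4}\|f\|_\gamma\le\|f\|_X .
\end{equation}

\section{Damping Estimates}\label{Sect:Damping}
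This section proves the following estimates for $\cO$ and $\cL$.

\begin{pro}\label{pro:damp}
There are $c_1,a\in(0,1)$ such that the following holds. Let $W$ be real with $\|W\|_{L^\infty H^4}\le c_1\nu^{1/2}$, and let the rate $\gamma$ in the norms be any number in $[0,2a\nu^{1/2}]$. Let $\de N$ and $g$ belong to $C([0,T];L^2)\cap L^2(0,T;H^1)$. Then
\begin{equation}\label{dampN}
\|\de N\|_Y\lesssim\|\de N(0)\|+\|\cO N\|_{X'}.
\end{equation}
If $\cL g=f+kU'(\phi+\pa_zN)$, then
\begin{equation}\label{dampg}
\|g\|_X\lesssim\|g(0)\|+\|f\|_{X'}+\|\na\phi\|_\gamma+\|\de N(0)\|+\|\cO N\|_{X'}.
\end{equation}
\end{pro}

Subsection \ref{Sect:D1} treats $W=0$. In Subsection \ref{Sect:D2} we remove $W$ by a change of coordinates.

\subsection{The Kolmogorov Flow}\label{Sect:D1}
Let $n\in\zz$ and $l\in\alpha'\zz$ be the frequencies of $y$ and $z$, and set
\[
h=(k^2+l^2)^{1/2},\qquad \rho_n=(n^2+h^2)^{1/2},\qquad \mu=\nu/k\le1/4 .
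\]
On sequences indexed by $n$, the functions $U$ and $U'$ act by
\[
(Uq)_n=\tfrac12(q_{n+1}+q_{n-1}),\qquad (U'q)_n=\tfrac1{2i}(q_{n+1}-q_{n-1}).
\]
For $\iota\in\{0,1\}$ put
\[
J_\iota=1+\iota\de^{-1}=1-\iota\rho^{-2},\qquad \cA_\iota=ikUJ_\iota-\nu\de .
\]
When $W=0$ we have $\cL=\pa_t+\cA_0$ and $\cO=(\pa_t+\cA_1)\de$. The assumption $\alpha>1$ gives $0<1-\alpha^{-2}\le J_\iota\le1$.

For a wave speed $\lambda\in\rr$ define
\[
p=\max\Big\{\mu^{1/4},\ \min\{1,|\lambda-1|^{1/2},|\lambda+1|^{1/2}\}\Big\},\qquad m=1+hp .
\]
For $|\lambda|\le1$, the number $p$ measures $|U'|$ at the points where $U=\lambda$, cut off at the viscous scale $\mu^{1/4}$. On sequences we use the $\ell^2$ norm $\|\cdot\|$ and the norms
\begin{align*}
|q|_0^2&=\mu\|\rho q\|^2+\mu^{1/2}\|q\|^2+h^2m^{-1}\|\rho^{-1}U'q\|^2,\\
|q|_1^2&=\mu\|\rho q\|^2+\mu^{1/2}\|q\|^2+m\|\rho^{-1}q\|^2 .
\end{align*}
Their duals with respect to $\ell^2$ are denoted by $|\cdot|_\iota^*$. The next lemma is proved in Appendix \ref{App:res}.

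\begin{lem}\label{lem:res}
For $\iota\in\{0,1\}$, $0<\mu\le1/4$, $h\ge\alpha$, $\lambda\in\rr$ and $\rho q\in\ell^2$,
\[
|q|_\iota\lesssim\big|(UJ_\iota-\lambda-i\mu\rho^2)q\big|_\iota^* .
\]
\end{lem}

For a function $q(t,y,z)$ with $t\in\rr$, let $\widehat q(\lambda,n,l)$ be its Fourier transform in the modes $e^{-ik\lambda t+iny+ilz}$, normalized to be unitary. Define
\[
\|q\|_{\cH_\iota}^2=k\sum_l\int_\rr|\widehat q(\lambda,\cdot,l)|_\iota^2\,d\lambda,
\]
and let $\cH_\iota^*$ be the dual space with respect to $L^2L^2$. In these variables $\pa_t+\cA_\iota$ becomes $ik(UJ_\iota-\lambda-i\mu\rho^2)$. Therefore Lemma \ref{lem:res} gives
\begin{equation}\label{resH}
\|q\|_{\cH_\iota}\lesssim\|(\pa_t+\cA_\iota)q\|_{\cH_\iota^*},\qquad q\in L^2(\rr;H^1).
\end{equation}

\begin{lem}\label{lem:time}
If $(\pa_t+\cA_\iota)q=f$ on $I=[s,s']$, then
\[
\sup_I\|q\|+\|\mathbf 1_Iq\|_{\cH_\iota}\lesssim\|q(s)\|+\|\mathbf 1_If\|_{\cH^*_\iota}.
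\]
\end{lem}

\begin{proof}
We first show that multiplication by the indicator of a time interval is uniformly bounded on $\cH_\iota$, and hence on $\cH_\iota^*$. In the variable $\lambda$, this operation is a combination of the identity and of Hilbert transforms conjugated by unimodular functions. By the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}, the Hilbert transform is bounded on $L^2(\rr,w\,d\lambda)$, with a bound depending only on
\[
[w]=\sup_{Q\text{ interval}}\ |Q|^{-2}\int_Qw\int_Qw^{-1}.
\]
This quantity is finite for constants and for $|\lambda\pm1|^{1/2}$. It does not change under $w\mapsto1/w$ or under multiplication by a positive constant, and $[\max(w_1,w_2)]\le[w_1]+[w_2]$. Since $m\approx\max(1,hp)$, we get $[m]=[1/m]\lesssim1$. The $\cH_\iota$ norm depends on $\lambda$ only through the weights $m$ and $1/m$, so the claim follows.

Suppose that $q(s)=0$. Extend $f$ by zero, and extend $q$ as the solution that vanishes for $t<s$. The identity
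\begin{equation}\label{energy}
\tfrac12\tfrac d{dt}\|J_\iota^{1/2}q\|^2+\nu\|J_\iota^{1/2}\na q\|^2={\rm Re}\,\langle f,J_\iota q\rangle
\end{equation}
shows that $q\in L^2(\rr;H^1)$, so \eqref{resH} bounds $\|q\|_{\cH_\iota}$. The operators $J_\iota^{\pm1}$ are bounded on $\cH_\iota$. Integrating \eqref{energy} over $[s,t]$ and using the claim, we also bound $\|q(t)\|$.

The initial data are handled by duality, as in Kato's smoothing theory \cite{Ka}. We have shown that $f\mapsto\int_Ie^{-(s'-t)\cA_\iota}f(t)\,dt$ is bounded from $\cH_\iota^*$ to $L^2$. Its adjoint $\psi\mapsto\mathbf 1_Ie^{-(s'-t)\cA_\iota^*}\psi$ is then bounded from $L^2$ to $\cH_\iota$. Now $\cA_\iota^*=J_\iota\overline{\cA_\iota}J_\iota^{-1}$, where $\overline{\cA_\iota}=-ikUJ_\iota-\nu\de$ is the complex conjugate of $\cA_\iota$. Since $m$ is even in $\lambda$ and $l$, the $\cH_\iota$ norm is invariant under complex conjugation and under translation and reflection in time. Hence $\|\mathbf 1_Ie^{-(t-s)\cA_\iota}\psi\|_{\cH_\iota}\lesssim\|\psi\|$.
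\end{proof}

Take $\gamma=0$ and consider functions supported in $I$. Since $m\ge1$, the left side in Lemma \ref{lem:time} controls $\|q\|_X$ for $\iota=0$ and $\|q\|_Y$ for $\iota=1$. By duality,
\begin{equation}\label{dual1}
\|f\|_{\cH_\iota^*}\le\|f\|_{X'},\qquad \|f\|_{\cH_1^*}\le k^{-1/2}\|\na f\|_{L^2L^2}.
\end{equation}
Likewise $\|kU'\phi\|_{\cH_0^*}\le k^{1/2}\|m^{1/2}h^{-1}\rho\widehat\phi\|_{L^2}$. Using $m\le2h$, $k\le h$ and $|l|\le h$, we obtain
\begin{equation}\label{dual2}
\|kU'\phi\|_{\cH_0^*}\lesssim\|\na\phi\|_{L^2L^2},\qquad \|kU'\pa_zN\|_{\cH_0^*}\le\|\de N\|_{\cH_1}.
\end{equation}
The weight $m$ was introduced so that the last inequality loses no derivative.

\subsection{Coordinates Moving with the Streak}\label{Sect:D2}
For large $k$, the term $ikW$ exceeds the dissipation rate $(\nu k)^{1/2}$. We remove it by the shift $x\mapsto x-\int W\,dt$ on short time intervals.

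\begin{proof}[Proof of Proposition \ref{pro:damp}]
\emph{Step 1: short intervals, $\gamma=0$.} Let $K\ge1$, and let $I=[s,s']$ have length at most $K(\nu k)^{-1/2}$. Set $\vartheta=c_1K$, which we assume to be small, and
\[
E=\exp\Big(ik\int_s^tW\,d\tau\Big).
\]
Since $H^4\subset C^2$ in two dimensions, $|\na_{y,z}E|\lesssim\vartheta k^{1/2}$ and $|\na^2_{y,z}E|\lesssim\vartheta k$. Hence multiplication by $E^{\pm1}$ is bounded for the norms $\||\na|^{\pm1}\cdot\|$, and so on $X$, $Y$ and $X'$. Moreover,
\begin{equation}\label{commE}
\|[\de,E]q\|+\|\na(E_zq)\|\lesssim\vartheta k^{1/2}\|\na q\|,\qquad \nu\|[\de,E]q\|_{X'}\lesssim\vartheta\|q\|_X .
\end{equation}
The second bound follows from the first because $|\na|\ge k$.

Define $\widetilde N$ by $\de\widetilde N=E\de N$, and let $\psi=EN-\widetilde N$. Then $\de\psi=[\de,E]N$, so
\begin{equation}\label{psi}
\|\de\psi\|_{L^2L^2}+\|\na(E_zN)\|_{L^2L^2}\lesssim\vartheta\|\de N\|_Y .
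\end{equation}
The identity $(\pa_t+\cA_0)(Eq)=E\cL q-\nu[\de,E]q$ gives
\begin{align*}
(\pa_t+\cA_1)\de\widetilde N&=E\cO N-\nu[\de,E]\de N-ikU\psi,\\
(\pa_t+\cA_0)(Eg)&=Ef-\nu[\de,E]g+kU'\big(E\phi+\pa_z\psi-E_zN\big)+kU'\pa_z\widetilde N .
\end{align*}
We apply Lemma \ref{lem:time} together with \eqref{dual1}--\eqref{psi}. With all norms taken on $I$,
\begin{align*}
\|\de N\|_Y+\|\mathbf 1_I\de\widetilde N\|_{\cH_1}&\lesssim\|\de N(s)\|+\|\cO N\|_{X'}+\vartheta\|\de N\|_Y,\\
\|g\|_X&\lesssim\|g(s)\|+\|f\|_{X'}+\|\na\phi\|_{L^2L^2}+\vartheta\|g\|_X+\vartheta\|\de N\|_Y+\|\mathbf 1_I\de\widetilde N\|_{\cH_1}.
\end{align*}
For small $\vartheta$ this proves \eqref{dampN} and \eqref{dampg} on $I$, with constants independent of $K$.

\emph{Step 2: long intervals, $\gamma=0$.} Let $t_j=jK(\nu k)^{-1/2}$, $I_j=[t_j,t_{j+1}]\cap[0,T]$ and $S=\|\de N\|+\|g\|$. Fix nearly optimal decompositions of $f$ and $\cO N$ in the definition of $X'$ on $[0,T]$. Let $F_j$ be the sum of the resulting forcing norms on $I_j$, including that of $\na\phi$. Then $(\sum F_j^2)^{1/2}$ is bounded by a constant times the forcing norms on $[0,T]$.

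If $t_{j+1}\le T$, Step 1 gives $(\nu k)^{1/2}\int_{I_j}S^2\lesssim(S(t_j)+F_j)^2$. So there is $s\in I_j$ with $S(s)\lesssim K^{-1/2}(S(t_j)+F_j)$. Step 1 on $[s,t_{j+1}]$ now yields
\[
S(t_{j+1})\le CK^{-1/2}S(t_j)+CF_j .
\]
Fix $K$ with $CK^{-1/2}\le1/2$, and then fix $c_1$ so that $\vartheta$ is small. It follows that $\sum S(t_j)^2\lesssim S(0)^2+\sum F_j^2$. Summing the squares of the estimates of Step 1 proves \eqref{dampg}. The same argument with $S=\|\de N\|$ proves \eqref{dampN}.

\emph{Step 3: the weight.} Apply Step 2 to $e^{\gamma t}N$ and $e^{\gamma t}g$. The additional forces are $\gamma e^{\gamma t}\de N$ and $\gamma e^{\gamma t}g$. By \eqref{absorb} they contribute $O(a)\|\de N\|_X$ and $O(a)\|g\|_X$, which are absorbed when $a$ is small.
\end{proof}

\section{Streak Estimates}\label{Sect:Streak}
We now prove Theorem \ref{thm:lin}. Fix $a$ as in Proposition \ref{pro:damp}, and let $\gamma=a\nu^{1/2}$ and $\delta=c_*\nu^{1/2}$ with $c_*\le c_1$. The implicit constants do not depend on $c_*$. We denote the $k$-th Fourier modes of $u_\nq$, $P_\nq$ and $G$ by $(u^1,v,w)$, $P$ and $G$, and put
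\[
\cD=\|\de(u^1,v,w)(0)\|+\nu^{-1/2}\|(kG,\pa_zG^2,\pa_zG^3)\|_\gamma .
\]
Subsection \ref{Sect:S1} introduces the new unknowns, and Subsection \ref{Sect:S2} estimates them.

\subsection{The New Unknowns}\label{Sect:S1}
Let $B=\pa_z\La^{-2}$, so that $\La B$ is bounded on $L^2$. A direct computation gives $\La^2[W,B]=-(W_{zz}+2W_z\pa_z)B-W_z$. Since $\|W\|_{C^2}\lesssim\delta$,
\begin{equation}\label{commB}
\|\La^2[W,B]f\|\lesssim\delta\|f\|.
\end{equation}
The two-dimensional Sobolev inequalities give, uniformly in $k$,
\begin{equation}\label{mult}
\||\na|^j(Ff)\|\lesssim\|F\|_{H^2_{y,z}}\||\na|^jf\|,\qquad j=0,1,2.
\end{equation}
This applies when $F$ is a first or second derivative of $W$.

Taking the divergence of \eqref{lin}, we find
\begin{equation}\label{vwP}
\cL v+\pa_yP=G^2,\qquad \cL w+\pa_zP=G^3,\qquad \de P=-2ik(V_yv+W_zw)+\na\cdot G .
\end{equation}
Define $\mathcal Mf=\de\cL f-2ik\pa_y(V_yf)$. Since $U''=-U$,
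\begin{equation}\label{M}
\mathcal Mf=\cO f+ik(W_{zz}-W_{yy})f+2ikW_z\pa_zf .
\end{equation}
Eliminating $P$ from the equation for $v$ gives
\begin{equation}\label{v}
\mathcal Mv=2ik\pa_y(W_zw)+F_v,\qquad F_v=-\La^2G^2-\pa_y(ikG^1+\pa_zG^3).
\end{equation}

Next let $\sigma=w-B\pa_yv$. Then $\La^2\sigma=ik(\pa_zu^1-ikw)$ is the $x$-derivative of the vertical vorticity. We have
\[
\cL B\pa_yv=B\pa_y\cL v+ik[W,B]\pa_yv-ikB(V_yv),\qquad -\pa_zP+B\pa_y^2P=B\de P .
\]
Thus \eqref{vwP} yields
\begin{equation}\label{sigma}
\cL\sigma=-ikU'Bv-2ikB(W_z\sigma)+\mathcal Sv+F_\sigma,
\end{equation}
where
\[
\mathcal Sv=-ikB(W_yv+2W_zB\pa_yv)-ik[W,B]\pa_yv,\qquad F_\sigma=\La^{-2}(k^2G^3+ik\pa_zG^1).
\]
By \eqref{commB} and the definition of $\cD$,
\begin{equation}\label{SF}
\|\La^2\mathcal Sv\|\lesssim\delta k\|\na v\|,\qquad \||\na|^{-1}F_v\|_\gamma+\|\La F_\sigma\|_\gamma\lesssim\nu^{1/2}\cD .
\end{equation}

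Let $\zeta$ solve the linear parabolic problem
\begin{equation}\label{zeta}
\cL\zeta=-ikB(v+2W_z\zeta),\qquad \zeta(0)=0,
\end{equation}
and define
\[
N=v+W_z\zeta,\qquad g=\sigma-U'\zeta .
\]
Parabolic regularity gives $\zeta\in C([0,T];H^2)\cap L^2(0,T;H^3)$, so the norms below are finite. Since $U'$ commutes with $B$, the first term on the right of \eqref{sigma} disappears from the equation for $g$:
\begin{equation}\label{g}
\cL g=-2ikB(W_zg)+\mathcal Sv+F_\sigma+\nu[\de,U']\zeta,\qquad g(0)=\sigma(0).
\end{equation}

For $N$, equation \eqref{v} and the definition of $\mathcal M$ give
\[
\mathcal MN=2ik\pa_y\big(W_z(w-V_y\zeta)\big)+\de\cL(W_z\zeta)+F_v .
\]
The main cancellation is that $U'\zeta$ drops out of
\[
w-V_y\zeta=g+B\pa_y(N-W_z\zeta)-W_y\zeta .
\]
Put $\Xi=(\pa_t-\nu\pa_y^2-\nu\pa_z^2)W$. By \eqref{zeta},
\[
\cL(W_z\zeta)=-ikW_zB(N+W_z\zeta)+\Xi_z\zeta-2\nu(W_{yz}\pa_y\zeta+W_{zz}\pa_z\zeta).
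\]
Combining these formulas with \eqref{M}, we arrive at
\begin{equation}\label{N}
\cO N=f_1+\pa_yf_2+\de f_3+F_v,
\end{equation}
where
\begin{align*}
f_1&=ik(W_{yy}-W_{zz})N-2ikW_z\pa_zN+2ik\pa_y(W_zB\pa_yN)-ik\de(W_zBN),\\
f_2&=2ikW_z\big(g-B\pa_y(W_z\zeta)-W_y\zeta\big),\\
f_3&=-ikW_zB(W_z\zeta)+\Xi_z\zeta-2\nu(W_{yz}\pa_y\zeta+W_{zz}\pa_z\zeta).
\end{align*}

\subsection{Estimates of the New Unknowns}\label{Sect:S2}
Set $\cR=\cD+\|\cO N\|_{X'}$. The following three lemmas hold when $c_*$ is small.

\begin{lem}\label{lem:zeta}
$\|\de N\|_Y+\|\La\zeta\|_X+\nu^{1/2}\|\na\La\zeta\|_X+\|\na v\|_\gamma\lesssim\cR$.
\end{lem}

\begin{lem}\label{lem:g}
$\nu^{-1/2}\|kW_zg\|_\gamma\lesssim c_*\cR$.
\end{lem}

\begin{lem}\label{lem:N}
$\|\cO N\|_{X'}\lesssim\cD+c_*\cR$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
For small $c_*$, Lemma \ref{lem:N} gives $\cR\lesssim\cD$. Since $v=N-W_z\zeta$, Lemma \ref{lem:zeta} and \eqref{mult} give $\|\na v\|_\gamma\lesssim\cD$ and
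\begin{equation}\label{vfinal}
\|\La\na v\|_X\lesssim\|\de N\|_X+\delta\|\na\La\zeta\|_X\lesssim\cD .
\end{equation}
Apply $\La^2$ to \eqref{sigma} and use $[W,\La^2]=W_{zz}+2W_z\pa_z$. This gives
\[
\cL\La^2\sigma=-ikU'\pa_zN+ikU'\pa_z(W_z\zeta)-ikW_{zz}\sigma+\La^2\mathcal Sv+\La^2F_\sigma .
\]
We use \eqref{dampg} with $-iN$ in place of $N$ and with $\phi=i\pa_z(W_z\zeta)$. Here $\|\na\phi\|_\gamma\lesssim\delta\|\na\La\zeta\|_\gamma\lesssim\cD$. By \eqref{absorb}, \eqref{SF} and \eqref{vfinal}, the last three terms have $X'$ norm $\lesssim c_*\|\La^2\sigma\|_X+\cD$. Hence $\|\La^2\sigma\|_X\lesssim\cD$.

Finally, $\La^2w=\La^2\sigma+\pa_z\pa_yv$ and $iku^1=-\pa_yv-\pa_zw$. Thus $\|\La^2w\|_X+\|k\La u^1\|_X\lesssim\cD$. We square these estimates and sum over $k$.
\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:zeta}]
Since $N(0)=v(0)$, the bound for $\de N$ is \eqref{dampN}.

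Let $D$ be either $ik$ or $\pa_z$, and put $B_D=DB$. This operator is bounded on $L^2$ and commutes with $U$ and $\na$. From \eqref{zeta},
\begin{equation}\label{Dzeta}
\cL D\zeta=-ikB_DN+R,\qquad R=-ikB_D(W_z\zeta)-ik[D,W]\zeta .
\end{equation}
Here $[D,W]$ is $0$ or $W_z$. Therefore $\|R\|\lesssim\delta\|\La\zeta\|$ and $\|\na R\|\lesssim\delta\|\na\La\zeta\|$.

The force $ikB_DN$ lacks the factor $U'$ required in \eqref{dampg}. We create this factor from the equation $\cL\de N=\cO N-ikUN$ and the identity $U^2+(U')^2=1$. The function $\xi=D\zeta-UB_D\de N$ satisfies
\[
\cL\xi=-ik(U')^2B_DN+R-UB_D\cO N-[\cL,UB_D]\de N,
\]
and
\[
[\cL,UB_D]=ikU\big(D[W,B]-[D,W]B\big)-\nu[\de,U]B_D .
\]
By \eqref{commB}, the first operator on the right has norm $O(\delta)$ on $L^2$. The operator $|\na|^{-1}[\de,U]$ is bounded on $L^2$. So $\|[\cL,UB_D]\de N\|_{X'}\lesssim\|\de N\|_X$. We apply \eqref{dampg} without the term $\pa_zN$ and with $\phi=-iU'B_DN$, for which $\|\na\phi\|_\gamma\lesssim\|\de N\|_Y$. The result is
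\[
\|D\zeta\|_X\lesssim\|\xi\|_X+\|\de N\|_X\lesssim\cR+c_*\|\La\zeta\|_X .
\]
Adding the two choices of $D$ gives $\|\La\zeta\|_X\lesssim\cR$. It follows that
\[
\|\na v\|_\gamma\lesssim\|\na N\|_\gamma+\delta\|\na\zeta\|_\gamma\lesssim\cR .
\]

For the gradient of $\La\zeta$, a direct energy estimate suffices. Since $|V_y|+|V_z|\lesssim1$, equation \eqref{Dzeta} gives
\[
\tfrac12\tfrac d{dt}\|\na D\zeta\|^2+\nu\|\de D\zeta\|^2
\lesssim\big(k\|D\zeta\|+k\|\na N\|+\|\na R\|\big)\|\na D\zeta\|
\lesssim\|\na\La\zeta\|^2+\|\de N\|^2 .
\]
Multiply by $e^{2\gamma t}$ and integrate. Since $\gamma\le1$ and $(\nu k)^{1/4}\le1+\nu^{1/2}k$, we obtain
\[
\|\na\La\zeta\|_X\lesssim\|\na\La\zeta\|_\gamma+\|\de N\|_\gamma\lesssim\nu^{-1/2}\cR .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:g}]
Write $g=g_1+g_2$, where
\[
\cL g_1=-2ikB(W_zg_1),\qquad g_1(0)=\sigma(0),
\]
and $g_2$ solves the equation in \eqref{g} with zero initial data. We apply \eqref{dampg} to $kg_1$ and $kg_2$, with $\phi=0$ and without the term $\pa_zN$. In both cases the term containing $B(W_zg_j)$ contributes $O(c_*)\|kg_j\|_X$ by \eqref{absorb}, and it is absorbed.

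For $g_2$, \eqref{SF} and Lemma \ref{lem:zeta} give
\[
\|kg_2\|_X\lesssim\nu^{-1/4}\big(\delta\|\na v\|_\gamma+\|kF_\sigma\|_\gamma\big)+\nu^{1/2}\|k\zeta\|_\gamma\lesssim\nu^{1/4}\cR .
\]
This step needs the bound on $\|\na v\|_\gamma$ with no loss in $\nu$. We conclude that $\|kg_2\|_\gamma\lesssim\cR$, and so $\|kW_zg_2\|_\gamma\lesssim\delta\cR$.

The part $g_1$ is not small, but it decays before the streak has grown. Proposition \ref{pro:damp} with the rate $2\gamma$ gives $\|kg_1\|_{2\gamma}\lesssim\nu^{-1/4}\cD$. Since $W(0)=0$, Duhamel's formula and \eqref{Wsmall} give $\|W(t)\|_{H^2}\le\delta\nu t$. Interpolating with the $H^4$ bound,
\[
\|W_z(t)\|_{L^\infty}\lesssim\|W(t)\|_{H^3}\lesssim\delta(\nu t)^{1/2}\lesssim\delta\nu^{1/4}e^{\gamma t}.
\]
Hence $\|kW_zg_1\|_\gamma\lesssim\delta\cD$. The lemma follows because $\delta\nu^{-1/2}=c_*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:N}]
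By \eqref{Wsmall}, $\|\Xi_z\|_{H^1}\le\nu\delta$. Therefore
\[
\|\na(\Xi_z\zeta)\|\lesssim\|\Xi_z\|_{H^1}\|\zeta\|_{L^\infty}+\|\Xi_z\|_{L^4}\|\na\zeta\|_{L^4}\lesssim\nu\delta\|\de\zeta\| .
\]
For the other terms in \eqref{N} we use \eqref{mult} and the boundedness of $kB$. We find
\[
\|f_1\|\lesssim\delta\|\de N\|,\qquad
\|f_2\|\lesssim\|kW_zg\|+\delta^2\|\na\zeta\|,\qquad
\|\na f_3\|\lesssim\delta^2\|\na\zeta\|+\nu\delta\|\de\zeta\| .
\]
Together with \eqref{absorb} and \eqref{SF}, these bounds give
\[
\|\cO N\|_{X'}\lesssim\cD+c_*\|\de N\|_X+\nu^{-1/2}\|kW_zg\|_\gamma+c_*^2\nu^{1/2}\|\na\zeta\|_\gamma+c_*\nu\|\de\zeta\|_\gamma .
\]
By Lemmas \ref{lem:zeta} and \ref{lem:g}, each of the last four terms is $O(c_*\cR)$.
\end{proof}

\section{Nonlinear Estimates}\label{Sect:NL}
We return to the three-dimensional notation and prove Proposition \ref{pro:boot}. Assume \eqref{small} and \eqref{Hyp}, and put $\eta=\cB c_0$.

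\subsection{The $x$-average Estimates}
Suppose that $(\pa_t-\nu\de)f=F_1+F_2$ on the $(y,z)$-torus, and that the right side has mean zero. The energy estimate and Poincar\'e's inequality give, for integers $s\ge0$,
\begin{equation}\label{heat}
\|f\|_{L^\infty H^{s+1}}\lesssim\|f(0)\|_{H^{s+1}}+\nu^{-1/2}\|F_1\|_{L^2H^s}+\nu^{-1}\|F_2\|_{L^\infty H^s}.
\end{equation}
We apply this to \eqref{W} with $s=3$. The contribution of the mean of $u_0^2$ goes into $F_2$, and the rest goes into $F_1$. We obtain
\begin{equation}\label{Wbound}
\|W\|_{L^\infty H^4}+\nu^{-1}\|(\pa_t-\nu\de)W\|_{L^\infty H^2}\lesssim\nu^{-1}\cE_b\lesssim\eta\nu^{1/2}.
\end{equation}

Since $\pa_zu_0^3=-\pa_yu_0^2$, and by the one-dimensional Sobolev inequality in each variable,
\begin{equation}\label{binf}
\|\pa_zb\|_{H^1}\lesssim\cE_b,\qquad \|b\|_{L^\infty}\lesssim\|b\|_{H^1}+\|\pa_y\pa_zb\|\lesssim\cE_b .
\end{equation}
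Using $H^1\subset L^4$, we deduce that $\|b\cdot\na b\|+\|\pa_z(b\cdot\na b)\|\lesssim\cE_b\|\na^2b\|$. With Lemma \ref{lem:prod}, the force $\Phi=(\Phi^2,\Phi^3)$ in \eqref{b} satisfies
\[
\|(\Phi,\pa_z\Phi)\|_{L^2L^2}\lesssim\nu^{-1/2}(\cE_b^2+\cE_\nq^2).
\]
Eliminating the pressure from \eqref{b} gives
\[
(\pa_t-\nu\de)\de u_0^2=\pa_z(\pa_z\Phi^2)-\pa_y(\pa_z\Phi^3).
\]
We test this equation with $\de u_0^2$, and we test \eqref{b} with $\de b$. Since the mean of $b$ is conserved, we get
\begin{equation}\label{Eb}
\cE_b\lesssim\ep+\nu^{-1}(\cE_b^2+\cE_\nq^2)\lesssim\ep+\eta\cB\ep .
\end{equation}
For \eqref{r} we use \eqref{heat} with $s=0$, together with \eqref{Wbound}, \eqref{binf} and Lemma \ref{lem:prod}:
\begin{equation}\label{Er}
\cE_r\lesssim\ep+\nu^{-1}\cE_\nq^2+\nu^{-1}\cE_b\big(\cE_r+\nu^{-1}\cE_b\big)\lesssim\ep+\eta\cB\nu^{-1/2}\ep .
\end{equation}

\subsection{Remainder Estimates}
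For small $\eta$, \eqref{Wbound} implies \eqref{Wsmall}. By Lemma \ref{lem:prod} and \eqref{binf}, the force \eqref{G} satisfies
\[
\|(\pa_xG,\pa_zG^2,\pa_zG^3)\|_\gamma\lesssim\nu^{-1/2}(\cE_\nq+\cE_b+\cE_r)\cE_\nq .
\]
Since $\cE_\nq+\cE_b+\cE_r\lesssim\eta\nu$, Theorem \ref{thm:lin} gives
\begin{equation}\label{En}
\cE_\nq\lesssim\ep+\nu^{-1}(\cE_\nq+\cE_b+\cE_r)\cE_\nq\lesssim\ep+\eta\cB\ep .
\end{equation}

\begin{proof}[Proof of Proposition \ref{pro:boot}]
Let $C$ be the largest of the constants in \eqref{Wbound} and \eqref{Eb}--\eqref{En}. It does not depend on $\cB$ or $c_0$. Take $\cB\ge2C$, and then take $c_0$ so small that $C\eta\le\min\{c_*,1/2\}$. Then \eqref{Con} holds.
\end{proof}

\appendix
\section{}
\subsection{Product Estimates}
We call a pair $(j,i)\in\{x,z\}\times\{1,2,3\}$ \emph{admissible} if $(j,i)\ne(z,1)$. These are the derivatives $\pa_jG^i$ that occur in Theorem \ref{thm:lin}.

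\begin{lem}\label{lem:prod}
Write $\tilde u=u_\nq$. For every admissible pair $(j,i)$,
\begin{gather*}
\|\tilde u\|_{L^\infty}^2+\|\tilde u\cdot\na\tilde u\|+\|\pa_j(\tilde u\cdot\na\tilde u^i)\|\lesssim\fe\fd,\\
\|\pa_j(\bar u\cdot\na\tilde u^i)\|+\|\pa_j(\tilde u\cdot\na\bar u^i)\|\lesssim\big(\|\bar u\|_{H^1}+\|\pa_zb\|_{H^1}\big)\fd .
\end{gather*}
\end{lem}

\begin{proof}
If $f$ has zero $x$-average, then $\|f\|\le\|\pa_xf\|$ and
\[
\|f\|_{L^2_yL^\infty_{x,z}}\lesssim\|\na_h\pa_xf\|,\qquad
\|f\|^2_{L^\infty_yL^2_{x,z}}\lesssim\|f\|\|\na f\|,\qquad
\|f\|_{L^\infty}\lesssim\|\na_h\na f\| .
\]
The first two follow from the one-dimensional Sobolev inequality. The third follows from the convergence of $\sum_{k\ne0,n,l}h^{-2}\rho_n^{-2}$. The same one-dimensional inequalities give $\|\tilde u\|_{L^\infty}^2\lesssim\|\na_h\pa_x\tilde u\|^2_{L^\infty_yL^2_{x,z}}\lesssim\fe\fd$.

For admissible pairs, $\|\na_h\pa_j\tilde u^i\|\lesssim\fe$ and $\|\na\na_h\pa_j\tilde u^i\|\lesssim\fd$. Consequently,
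\begin{align*}
\|\na_h\tilde u\|+\|\tilde u\|_{L^2_yL^\infty_{x,z}}+\|\tilde u^2\|_{L^\infty}+\|\na_h\tilde u^2\|_{L^\infty_yL^2_{x,z}}&\lesssim\fe,\\
\|(\tilde u,\pa_j\tilde u^i)\|_{L^\infty}+\|\na_h\pa_j\tilde u^i\|_{L^\infty_yL^2_{x,z}}+\|\na(\tilde u,\pa_j\tilde u^i)\|+\|\na\tilde u\|_{L^2_yL^\infty_{x,z}}&\lesssim\fd .
\end{align*}
Let $\tilde u^h=(\tilde u^1,\tilde u^3)$ and expand
\[
\pa_j(\tilde u\cdot\na\tilde u^i)=\pa_j\tilde u^h\cdot\na_h\tilde u^i+\tilde u^h\cdot\na_h\pa_j\tilde u^i+\tilde u^2\pa_y\pa_j\tilde u^i+\pa_j\tilde u^2\pa_y\tilde u^i .
\]
These four terms are bounded by pairing, in order, the four norms in the two lines above. In the first term, the factors placed in $L^\infty$ are $\pa_x\tilde u^i$ and $\pa_j\tilde u^3$. The first and third pairings also bound $\tilde u\cdot\na\tilde u$.

Next,
\[
\pa_j(\bar u\cdot\na\tilde u^i)=\pa_jr\,\pa_x\tilde u^i+r\,\pa_x\pa_j\tilde u^i+b\cdot\na_{y,z}\pa_j\tilde u^i+\pa_jb\cdot\na_{y,z}\tilde u^i .
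\]
We pair the four norms bounded by $\fd$, in order, with $\|\pa_jr\|$, $\|r\|_{L^2_yL^\infty_z}$, $\|b\|_{L^\infty}$ and $\|\pa_jb\|_{L^\infty_yL^2_z}$. Each of these is $\lesssim\|\bar u\|_{H^1}+\|\pa_zb\|_{H^1}$. Finally, $\tilde u\cdot\na\bar u^i$ contains only $\tilde u^2$ and $\tilde u^3$, and $\pa_j\bar u^i$ is either zero or a component of $\pa_zb$. Thus $\|\pa_j(\tilde u\cdot\na\bar u^i)\|\lesssim\fd\,(\|\na\bar u\|+\|\na\pa_zb\|)$.
\end{proof}

\subsection{The Resolvent Estimate}\label{App:res}
Viscosity controls the Fourier modes above a frequency $M$. The recurrence carries this control down to the frequency $1/p$, and below that frequency the potential is coercive.

\begin{proof}[Proof of Lemma \ref{lem:res}]
Let $F=(UJ_\iota-\lambda-i\mu\rho^2)q$, $g=J_\iota q$ and $\kappa=\iota/(\rho^2-1)$. Then $\iota\rho^{-2}\le\kappa\lesssim\iota\rho^{-2}$, $|g|_\iota\approx|q|_\iota$, and
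\begin{equation}\label{rec}
(U-\lambda)g=\lambda\kappa g+i\mu\rho^2(1+\kappa)g+F .
\end{equation}
The substitution $g_n\mapsto(-1)^n\overline{g_n}$ changes the sign of $\lambda$ and preserves the norms, so we assume $\lambda\ge0$. Put $A=|F|_\iota^*$ and $\Gamma^2=A|g|_\iota+A^2$. It suffices to prove $|g|_\iota\lesssim\Gamma$.

By duality, $F=F^{(1)}+F^{(2)}+F^{(3)}$, where
\[
\|\rho^{-1}F^{(1)}\|\le\mu^{1/2}A,\qquad \|F^{(2)}\|\le\mu^{1/4}A,
\]
and the last part is as follows. If $\iota=1$, then $\|\rho F^{(3)}\|\le m^{1/2}A$, and we set $\phi=0$. If $\iota=0$, then $F^{(3)}_n=\frac12(\phi_{n+1}-\phi_{n-1})$ with $\|\rho\phi\|\le hm^{-1/2}A$. Since $\rho\ge h$ and $\sum_n\rho_n^{-2}\lesssim1/h$,
\begin{equation}\label{phi}
\|\phi\|\le A,\qquad \sum_n|\phi_n|\lesssim(h/m)^{1/2}A\le p^{-1/2}A .
\end{equation}

\emph{Step 1: energy identities.} Write $(\pa g)_n=g_{n+1}-g_n$, so that $\|U'g\|\le\|\pa g\|$. Pairing \eqref{rec} with $g$ and taking the imaginary part gives
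\begin{equation}\label{im}
\mu\|\rho g\|^2\le\Gamma^2 .
\end{equation}
For a real sequence $0\le\chi\le1$ we have
\[
2\,{\rm Re}\,\langle(1-U)g,\chi^2g\rangle=\|\pa(\chi g)\|^2-\sum_n(\pa\chi)_n^2\,{\rm Re}(g_{n+1}\overline{g_n}).
\]
Also $|\chi^2g|_1\le|g|_1$, and $|\chi^2g|_0\lesssim|g|_0$ if $|\pa\chi|\lesssim\mu^{1/4}$. We pair \eqref{rec} with $\chi^2g$ and take the real part. If $\iota=1$ or $|\pa\chi|\lesssim\mu^{1/4}$, we obtain
\begin{equation}\label{re}
\tfrac12\|\pa(\chi g)\|^2+\lambda\|\kappa^{1/2}\chi g\|^2\le(1-\lambda)\|\chi g\|^2+\tfrac12\sum_n(\pa\chi)_n^2|g_ng_{n+1}|+C\Gamma^2 .
\end{equation}

\emph{Step 2: the case $\lambda\ge1-\mu^{1/2}$.} Here $\lambda\ge1/2$. Summation by parts gives
\[
\|g\|^2=-\sum_n(n+\tfrac12)\big(|g_{n+1}|^2-|g_n|^2\big)\le3\|\pa g\|\|\rho g\|,
\]
so $\mu^{1/2}\|g\|^2\le3\Gamma\|\pa g\|$ by \eqref{im}. Since $p^2\le\mu^{1/2}+(\lambda-1)_+$, estimate \eqref{re} with $\chi=1$ yields
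\[
\|\pa g\|+p\|g\|+\iota\|\rho^{-1}g\|\lesssim\Gamma .
\]
This proves $|g|_\iota\lesssim\Gamma$, because $p\ge\mu^{1/4}$ and
\[
h^2m^{-1}\|\rho^{-1}U'g\|^2\le m^{-1}\|\pa g\|^2,\qquad
m\|\rho^{-1}g\|^2\le\|\rho^{-1}g\|^2+p\|g\|\|\rho^{-1}g\| .
\]

From now on $0\le\lambda<1-\mu^{1/2}$. Then $p^2=1-\lambda$, and $\lambda=\cos\theta$ with $\theta\in(0,\pi/2]$ and $\theta\approx\sin\theta\approx p$. Set $M=\lceil(p/\mu)^{1/3}\rceil$, so that
\begin{equation}\label{Mrel}
\mu M^3\approx p,\qquad M\ge\mu^{-1/4}\ge1/p .
\end{equation}

\emph{Step 3: the case $h>M$.} Here $m\approx hp$, and \eqref{im} gives $\|g\|^2\le\Gamma^2/(\mu h^2)$. By \eqref{Mrel}, $(\mu^{1/2}+p/h)\|g\|^2\lesssim\Gamma^2$. This also bounds $m\|\rho^{-1}g\|^2$. By \eqref{re} with $\chi=1$, we have $m^{-1}\|\pa g\|^2\lesssim(p/h)\|g\|^2+\Gamma^2\lesssim\Gamma^2$. So $|g|_\iota\lesssim\Gamma$.

In the remaining steps $h\le M$, and therefore $m\lesssim pM$.

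\emph{Step 4: high frequencies.} For $|n|\ge M/2-1$ we have $\rho_n\gtrsim M$. So \eqref{im} and \eqref{Mrel} give $\sum_{|n|\ge M/2-1}|g_n|^2\lesssim(M/p)\Gamma^2$. Use \eqref{re} with $\chi=0$ for $|n|\le M/2$, $\chi=1$ for $|n|\ge M$, and $|\pa\chi|\le2/M$. We get
\begin{equation}\label{tail}
\sum_{|n|>M}\big(|(\pa g)_n|^2+p^2|g_n|^2\big)\lesssim pM\,\Gamma^2 .
\end{equation}

\emph{Step 5: propagation.} Define
\[
\omega_n^\pm=g_{n+1}-e^{\pm i\theta}g_n-\phi_{n+1}-e^{\mp i\theta}\phi_n,\qquad s_n=|\omega_n^+|+|\omega_n^-| .
\]
Since $\omega_n^+-\omega_n^-=-2i\sin\theta\,(g_n-\phi_n)$, we have
\begin{equation}\label{equiv}
\begin{gathered}
p|g_n|\lesssim s_n+p|\phi_n|,\qquad |(\pa g)_n|\lesssim s_n+|\phi_n|+|\phi_{n+1}|,\\
s_n\lesssim|(\pa g)_n|+p|g_n|+|\phi_n|+|\phi_{n+1}| .
\end{gathered}
\end{equation}
By \eqref{tail} and \eqref{phi}, there is an integer $j\in(M,2M]$ with $s_j\lesssim p^{1/2}\Gamma$. A direct computation gives
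\[
\omega_n^\pm-e^{\mp i\theta}\omega_{n-1}^\pm=2\big((U-\lambda)g\big)_n-(\phi_{n+1}-\phi_{n-1})+(e^{\mp2i\theta}-1)\phi_{n-1}.
\]
We insert \eqref{rec} and recall that either $\kappa$ or $\phi$ vanishes. This yields
\begin{equation}\label{gron}
s_{n-1}\le(1+C\kappa_n/p)s_n+CR_n+C\iota|F_n^{(3)}|,
\end{equation}
where $R_n=\mu\rho_n^2|g_n|+|F_n^{(1)}|+|F^{(2)}_n|+p|\phi_{n-1}|$. For $|n|\le2M$ we have $\rho_n\lesssim M$. The Cauchy--Schwarz inequality, \eqref{phi}, \eqref{im} and \eqref{Mrel} give
\[
\sum_{|n|\le2M}R_n\lesssim\big(\mu^{1/2}M^{3/2}+\mu^{1/4}M^{1/2}+p^{1/2}\big)\Gamma\lesssim p^{1/2}\Gamma .
\]

Let $n_0=\lfloor1/(10p)\rfloor$ if $\iota=1$ and $hp<1/10$, and let $n_0=0$ otherwise. In the first case $n_0\ge1$, $n_0\approx1/p$ and $m\approx1$. For $\iota=1$ we have, in both cases,
\begin{equation}\label{sumrho}
\sum_{|n|\ge n_0}\rho_n^{-2}\lesssim\frac1{h+n_0}\lesssim\frac pm .
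\end{equation}
Hence $\sum_{n\ge n_0}\kappa_n\lesssim p$ and $\iota\sum_{n\ge n_0}|F^{(3)}_n|\lesssim p^{1/2}A$. Iterating \eqref{gron} downward from $j$, we conclude that $s_n\lesssim p^{1/2}\Gamma$ for $n_0\le n\le M$. The reflection $n\mapsto-n$ gives the corresponding bound for negative $n$. By \eqref{equiv},
\begin{equation}\label{point}
|g_n|\lesssim p^{-1/2}\Gamma+|\phi_n|\qquad\text{for }n_0\le|n|\le M .
\end{equation}
When $n_0=0$, we also have $|(\pa g)_n|\lesssim p^{1/2}\Gamma+|\phi_n|+|\phi_{n+1}|$ for $|n|\le M$.

\emph{Step 6: conclusion for $\iota=0$.} Here $n_0=0$. Combining Step 5 with \eqref{tail} and \eqref{phi}, and using $\mu^{1/2}M\le\mu M^3\approx p$, we find
\begin{gather*}
\mu^{1/2}\|g\|^2\lesssim\Big(\frac{\mu^{1/2}M}{p}+1\Big)\Gamma^2\lesssim\Gamma^2,\\
\|\rho^{-1}U'g\|^2\lesssim\|\rho^{-1}\pa g\|^2\lesssim\Big(\frac ph+\frac1{h^2}+\frac pM\Big)\Gamma^2\lesssim\frac m{h^2}\Gamma^2 .
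\end{gather*}
With \eqref{im}, this gives $|g|_0\lesssim\Gamma$.

\emph{Step 7: conclusion for $\iota=1$.} By \eqref{point}, \eqref{sumrho} and \eqref{tail},
\[
m\sum_{|n|\ge n_0}\rho_n^{-2}|g_n|^2\lesssim\Big(1+\frac m{pM}\Big)\Gamma^2\lesssim\Gamma^2 .
\]
Suppose that $n_0>0$. Let $\chi$ equal $1$ for $|n|\le n_0$, vanish for $|n|\ge2n_0$, and be affine in between. On its support $\rho^2\le h^2+4n_0^2\le1/(20p^2)$. Also $\lambda=1-p^2\ge1/2$. So $\lambda\kappa\ge10p^2$ on the support, and the term $(1-\lambda)\|\chi g\|^2$ in \eqref{re} is absorbed by the left side. Since $2n_0\le M$ and $m\approx1$, estimate \eqref{point} gives
\[
m\sum_{|n|\le n_0}\rho_n^{-2}|g_n|^2\lesssim\Big(\frac1{n_0p}+1\Big)\Gamma^2\lesssim\Gamma^2 .
\]
Thus $m\|\rho^{-1}g\|^2\lesssim\Gamma^2$ for both values of $n_0$. Finally, $\mu^{1/2}\|g\|^2\le\mu^{1/2}\|\rho g\|\|\rho^{-1}g\|\lesssim\Gamma^2$, and therefore $|g|_1\lesssim\Gamma$.
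\end{proof}

\begin{thebibliography}{99}
\footnotesize
\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.} 185 (2017).
\bibitem{BVW} J. Bedrossian, V. Vicol and F. Wang, The Sobolev stability threshold for 2D shear flows near Couette, \emph{J. Nonlinear Sci.} 28 (2018).
\bibitem{Ch} S. J. Chapman, Subcritical transition in channel flows, \emph{J. Fluid Mech.} 451 (2002).
\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang, Nonlinear stability for 3-D plane Poiseuille flow in a finite channel, arXiv:2310.11694.
\bibitem{CJWZ} Q. Chen, H. Jia, D. Wei and Z. Zhang, Asymptotic stability of the Kolmogorov flow at high Reynolds numbers, arXiv:2510.13181.
\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, arXiv:2006.00721.
\bibitem{He} S. He, Enhanced dissipation and blow-up suppression in a chemotaxis-fluid system, arXiv preprint, July 2022.
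\bibitem{HMW} R. Hunt, B. Muckenhoupt and R. Wheeden, Weighted norm inequalities for the conjugate function and Hilbert transform, \emph{Trans. Amer. Math. Soc.} 176 (1973).
\bibitem{IMM} S. Ibrahim, Y. Maekawa and N. Masmoudi, On pseudospectral bound for non-selfadjoint operators and its application to stability of Kolmogorov flows, arXiv:1710.05132.
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, Pseudospectral bound and transition threshold for the 3D Kolmogorov flow, \emph{Comm. Pure Appl. Math.} 73 (2020); arXiv:1801.05645.
\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, \emph{J. Appl. Math. Mech.} 25 (1961).
\bibitem{RRS} J. C. Robinson, J. L. Rodrigo and W. Sadowski, \emph{The Three-Dimensional Navier--Stokes Equations}, Cambridge University Press, 2016.
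\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, Hydrodynamic stability without eigenvalues, \emph{Science} 261 (1993).
\bibitem{WZ} D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in Sobolev space, \emph{Comm. Pure Appl. Math.} 74 (2021); arXiv:1803.01359.
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, arXiv:1711.01822.
\bibitem{Zh} N. Zhang, Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier, arXiv:2611.28750.
\end{thebibliography}
\end{document}
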